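# Global weak solutions for heat-conducting compressible power-law fluids, including the ideal gas in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the compressible Navier–Stokes–Fourier system on $\mathbb T^d$, $d=2,3$, with a nonlinear viscous stress of growth $p>d$. The initial data have finite energy and entropy and may contain vacuum. For $d=2$ no cold pressure is needed: the pressure is that of an ideal gas with radiation. In this case the a priori bounds leave the velocity gradient below the natural exponent $p$. We identify the stress by a Lipschitz truncation adapted to the density, followed by an integration over the truncation level.

**Contents.** 1. Introduction. 2. Structure assumptions and notation. 3. Weak solution. 4. Main results. 5. Some useful lemmas. 6. Approximations. 7. Estimates for the pressure. 8. An estimate for the stress below the natural exponent. 9. Compactness of the density. 10. Proof of the main results. Appendix A. Lipschitz truncation with a density weight.

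## 1. Introduction

The large-data theory of compressible viscous flow in several dimensions goes back to Lions [23]. Feireisl [15] and Feireisl–Novotný [17] extended it to heat-conducting Newtonian fluids. We consider the system

$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}S(\theta,Du),\\
&\partial_t\eta+\operatorname{div}(\eta u)-\operatorname{div}\frac{\kappa(\theta)\nabla\theta}{\theta}=\frac{S(\theta,Du):Du}{\theta}+\frac{\kappa(\theta)|\nabla\theta|^2}{\theta^2}.
\end{aligned}\tag{1.1}
$$

Here $\rho,u,\theta,\eta$ are the density, velocity, temperature and entropy density. The stress is modeled on $(1+|Du|^2)^{(p-2)/2}Du$, and

$$P=\rho\theta+\delta\rho^\gamma+\tfrac a3\theta^4 .$$

Two features of (1.1) lie outside the existing theory.

The first is the *nonlinear stress*. For barotropic flow, weak solutions were constructed by Mamontov [24] under exponential growth of $S$, and by Feireisl–Liao–Málek [16] for a law that keeps $\operatorname{div}u$ bounded. Zhikov–Pastukhova [29] proposed an argument for power laws. As explained in [9], it has a gap at the flux $\operatorname{div}(Su)$, because $u$ has no known compactness in time. Other results concern dissipative solutions [1], Stokes approximations [5, 28], steady flows [9] and one space dimension [6, 14, 21]. We know of no large-data existence theorem for weak solutions of the heat-conducting power-law system in dimension $d\ge2$.

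The second is the *ideal gas law*, that is, $\delta=0$. The Newtonian theory needs a pressure that persists at zero temperature [7, 15, 17]. In two dimensions, Pokorný–Skříšovský [27] weakened this term to $\rho$ times a power of $\log(1+\rho)$. The ideal gas has been treated for multipolar fluids, whose stress contains higher derivatives [26].

We prove existence for all $p>d$ when $\delta>0$, and for all $p>2$ when $\delta=0$ and $d=2$. In both cases $\kappa$ grows like a sufficiently large power. For $\delta>0$ one has the natural estimate

$$\iint|Du|^p\le C,\tag{1.2}$$

whereas for $\delta=0$ the entropy balance only gives

$$\iint\frac{|Du|^p}{\theta}\le C.\tag{1.3}$$

In neither case do the a priori bounds allow $u$ as a test function in the momentum equation.

We use the idea behind the difference estimates of Adimurthi–Byun–Park [4], which build on [3, 19, 20]. They test with a Lipschitz truncation at level $\lambda$ and integrate the result against $\lambda^{-1-\beta}d\lambda$, obtaining estimates below the natural exponent. Here the appropriate measure is the end point one, $d\lambda/(\lambda\log\lambda)$. It corresponds to the class $L^p/\log L$ familiar from [18].

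The usual parabolic truncation, applied to incompressible fluids in [11], requires control of $\partial_tu$. Only $\partial_t(\rho u)$ is controlled here, an obstacle already noted in [2]. We therefore truncate by projecting $u(t)$ onto a set of Lipschitz functions in $L^2(\rho(t)\,dx)$. For $p>d$ the projection changes $u$ only where a maximal function is large. It also satisfies an exact chain rule in time, even in the presence of vacuum.

The paper is organized as follows. Sections 2–4 contain the assumptions, the notion of solution and the results. Section 5 collects tools, and Section 6 constructs approximate solutions. Sections 7 and 8 contain the two main estimates. We prove compactness of the density in Section 9 and conclude in Section 10. The truncation is constructed in Appendix A.

## 2. Structure assumptions and notation

Throughout, $d\in\{2,3\}$, $p>d$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $T<\infty$ is arbitrary and $Q=(0,T)\times\mathbb T^d$.

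### 2.1. Structure of the stress and of the heat flux

The map $S:(0,\infty)\times\mathbb R^{d\times d}_{\rm sym}\to\mathbb R^{d\times d}_{\rm sym}$ is continuous. For some $\Lambda_0,\Lambda_1>0$,

$$
\begin{gathered}
|S(\theta,A)|\le\Lambda_1(|A|+|A|^{p-1}),\\
(S(\theta,A)-S(\theta,B)):(A-B)\ge\Lambda_0(|A-B|^2+|A-B|^p).
\end{gathered}\tag{2.1}
$$

Neither isotropy nor a potential is assumed. The conductivity is continuous, and

$$\Lambda_0(1+\theta^\alpha)\le\kappa(\theta)\le\Lambda_1(1+\theta^\alpha),\qquad\alpha\ge5.\tag{2.2}$$

### 2.2. Structure of the thermodynamic functions

Fix $a,c_v>0$, $\delta\ge0$ and the monatomic exponent $\gamma=1+2/d$. Note that $p'<\gamma\le2$. The energy and entropy densities associated with $P$ are

$$
E=\tfrac12\rho|u|^2+c_v\rho\theta+\frac{\delta\rho^\gamma}{\gamma-1}+a\theta^4,\qquad
\eta=c_v\rho\log\theta-\rho\log\rho+\tfrac{4a}3\theta^3 .
$$

### 2.3. Initial data

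Measurable data $(\rho_0,u_0,\theta_0)$ are *admissible* if $\rho_0\ge0$, $\int\rho_0>0$, $\theta_0>0$, and $E_0$, $\rho_0\log\rho_0$, $\rho_0\log\theta_0$ are integrable. A sequence of data *converges* if the corresponding $\rho_0$, $\rho_0u_0$, $E_0$, $\eta_0$ converge in $L^1$.

Admissible data are limits of *regular* data, meaning that $\rho_0,\theta_0$ are smooth and positive and $u_0$ is a trigonometric polynomial. To see this, truncate the data, add a small constant to the density and take Fejér means.

### 2.4. Fixing a few exponents

If $\delta>0$, fix $s$ with $\max\{d,p-1\}<s<p$. If $\delta=0$, we assume

$$d=2,\qquad\alpha+4>\max\Big\{p-1,\frac2{p-2}\Big\}.\tag{2.3}$$

We can then fix $\ell\in(1,\alpha+4)$ and $s$ such that

$$\max\{2,p-1\}<s<\frac{p\ell}{\ell+1}.\tag{2.4}$$

In both cases $X=W^{1,s}(\mathbb T^d)$ is an algebra and embeds compactly in $C(\mathbb T^d)$.

### 2.5. Notation

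We write $m=\rho u$ and $(\nabla u)_{ij}=\partial_ju_i$, and $Du$ is the symmetric part of $\nabla u$. Unlabelled integrals $\int$ and $\iint$ are over $\mathbb T^d$ and $Q$. The spatial maximal operator is $M$, and $M_qf=(M|f|^q)^{1/q}$. Constants in $\lesssim$ are uniform along the sequence under discussion. Subsequences are not relabelled.

Fix a smooth concave function $T_1$ with $T_1(r)=r$ on $[0,1]$ and $T_1$ constant on $[3,\infty)$. Set $T_N(r)=NT_1(r/N)$. Let $\mathcal B$ be the class of $b\in C^1[0,\infty)$ that are affine for large $r$, and put $\hat b(r)=rb'(r)-b(r)$.

## 3. Weak solution

We use the formulation of Feireisl–Novotný [17].

**Definition 3.1.** A *weak solution* is a triple with $\rho\ge0$, $\theta>0$ a.e.,

$$E,\eta\in L^\infty(0,T;L^1),\qquad u\in L^s(0,T;X),\qquad\log\theta,\ \theta^{\alpha/2}\in L^2(0,T;H^1),$$

and the following properties. Equations are tested with functions in $C_c^\infty([0,T)\times\mathbb T^d)$.

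* **(W1)** For every $b\in\mathcal B$, $\ \partial_tb(\rho)+\operatorname{div}(b(\rho)u)+\hat b(\rho)\operatorname{div}u=0$, with initial value $b(\rho_0)$.
* **(W2)** For every test field $\psi$,
$$\int\rho_0u_0\cdot\psi(0)+\iint\big[m\cdot\partial_t\psi+(\rho u\otimes u-S(\theta,Du)+PI):\nabla\psi\big]=0.$$
* **(W3)** The third line of (1.1) holds with $\ge$ in place of $=$, with initial value $\eta_0$.
* **(W4)** $\int E(t)=\int E_0$ for a.e. $t$.

We say that (W2) holds *with error $R$* if its left side is bounded in absolute value by $\int_0^TR(t)\|\operatorname{div}\psi(t)\|_\infty\,dt$.

## 4. Main results

**Theorem 4.1.** Let $d\in\{2,3\}$, $p>d$ and $\delta>0$, and assume (2.1) and (2.2). For all admissible data, (1.1) has a weak solution with $u\in L^p(0,T;W^{1,p})$.

In two dimensions the cold pressure can be removed.

**Theorem 4.2.** Let $d=2$ and $p>2$, and assume (2.1)–(2.3). For all admissible data, (1.1) with

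$$P=\rho\theta+\tfrac a3\theta^4$$

has a weak solution.

**Remark 4.3.** The momentum equation contains no defect measure, and the stress equals $S(\theta,Du)$ almost everywhere, including the vacuum. The theorems do not cover $p\le d$, $a=0$, or $\delta=0$ in three dimensions. In particular, they do not treat the Newtonian ideal gas.

## 5. Some useful lemmas

The first lemma is the renormalization theorem of DiPerna–Lions [12].

**Lemma 5.1.** Let $u\in L^q(0,T;W^{1,q})$, $1<q<\infty$. Let $0\le f_i\in L^{q'}(Q)$ solve $\partial_tf_i+\operatorname{div}(f_iu)=h_i\in L^1(Q)$ with initial values $f_{0,i}\in L^1$. If $\Phi\in C^1([0,\infty)^n)$ has bounded gradient, then

$$\partial_t\Phi(f)+\operatorname{div}(\Phi(f)u)+(f\cdot\nabla\Phi(f)-\Phi(f))\operatorname{div}u=\nabla\Phi(f)\cdot h,$$

with initial value $\Phi(f_0)$.

Let $\mathcal Nh=\nabla\Delta^{-1}(h-\int h)$ and $\mathcal C(v,h)=(v\cdot\nabla)\mathcal Nh-\mathcal N\operatorname{div}(hv)$. Recall that $\mathcal N:L^q\to W^{1,q}$ is bounded for $1<q<\infty$.

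**Lemma 5.2.**

(a) For some $q<\infty$, $\|\mathcal C(v,h)\|_\infty\lesssim\|v\|_X\|h\|_q$.

(b) If $h_k\overset*\rightharpoonup0$ in $L^\infty(\mathbb T^d)$, then $\|\mathcal Nh_k\|_\infty+\sup_{\|v\|_X\le1}\|\mathcal C(v,h_k)\|_\infty\to0$.

(c) For $\rho\ge0$, $\int\rho|\mathcal N\operatorname{div}f|\lesssim\|f\|_\infty(1+\int\rho|\log\rho|)$.

*Proof.* We have $\mathcal C(v,h)(x)=\int k(x-y)(v(x)-v(y))h(y)\,dy$, where $k$ is smooth away from $0$ and $|k(x)|\lesssim|x|^{-d}$. By Morrey's inequality, the full kernel is $\lesssim\|v\|_X|x-y|^{1-d/s-d}$. This gives (a).

As $x$ ranges over $\mathbb T^d$ and $v$ over the unit ball of $X$, these kernels form a precompact set in $L^1(dy)$. This gives (b). Part (c) follows from the exponential integrability of singular integrals of bounded functions. ∎

The next lemma is a variant of [23, Lemma 5.1].

**Lemma 5.3.** Let $f_k\rightharpoonup f$ in $L^1(Q)$, with $t\mapsto\int f_k\varphi$ bounded in $BV(0,T)$ for every smooth $\varphi(x)$. Let $G_k\overset*\rightharpoonup G$ in $L^\infty(Q)$, with $\nabla G_k$ bounded in $L^2(Q)$. Then $f_kG_k\rightharpoonup fG$ in $L^1(Q)$.

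*Proof.* Let $J$ be a Fejér mean in $x$ of high order. Then $G_k-JG_k$ is bounded and uniformly small in measure. By equi-integrability, $f_k(G_k-JG_k)$ is uniformly small in $L^1$. For smooth $\varphi=\varphi_1(t)\varphi_2(x)$, each Fourier coefficient of $\varphi f_k$ converges strongly in $L^1(0,T)$. Hence $\iint\varphi f_kJG_k=\iint J(\varphi f_k)G_k\to\iint\varphi fJG$. ∎

## 6. Approximations

### 6.1. Energy and entropy estimates

**Lemma 6.1.** A triple satisfying (W1), (W3) and (W4) obeys

$$\operatorname*{ess\,sup}_t\int(E+\rho|\log\rho|+\rho|\log\theta|)+\iint\Big[\frac{|Du|^2+|Du|^p}\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big]\lesssim1,\tag{6.1}$$

$$\|\theta^{\alpha/2}\|_{L^2H^1}+\|\log\theta\|_{L^2H^1}+\|\theta\|_{L^q(Q)}\lesssim1\qquad(q<\alpha+8/d),\tag{6.2}$$

$$\|u(t)\|_\infty\lesssim1+\|\nabla u(t)\|_s.\tag{6.3}$$

The constants do not depend on $\delta$ and are uniform along convergent sequences of data.

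*Proof.* The positive part of each summand of $\eta$ is $\lesssim1+E$. Hence (W4) and the integrated form of (W3) give (6.1).

Since $\theta\in L^\infty L^4$, Poincaré's inequality bounds $\theta^{\alpha/2}$ in $L^2H^1$. Sobolev's and Hölder's inequalities then give the $L^q$ bound.

The mass is conserved and $\rho|\log\rho|$ is bounded in $L^1$. Thus $|\{\rho(t)\ge c\}|\ge c$ for some $c>0$. On this set $\log\theta(t)$ is bounded in $L^1$, so Poincaré's inequality applies to $\log\theta$.

Finally, (6.3) follows from Morrey's inequality and $|\int\rho u|\lesssim1$. ∎

### 6.2. Passing to the limit

**Lemma 6.2.** Let $(\rho_k,u_k,\theta_k)$ satisfy (W1), (W3) and (W4), with $\delta_k\to\delta$ and convergent data. Suppose that:

* $u_k\rightharpoonup u$ in $L^s(0,T;X)$;
* $t\mapsto\int m_k\cdot\varphi$ is equicontinuous for each trigonometric polynomial $\varphi$;
* $P_k$ and $(1+|u_k|)\rho_k(|\log\rho_k|+|\log\theta_k|)$ are equi-integrable on $Q$.

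Then the following hold along a subsequence.

(i) $\rho_k\to\rho$ and $m_k\to m=\rho u$ in $C([0,T];X^*)$, and $\rho_k(t)\rightharpoonup\rho(t)$ in $L^1$ for all $t$. Moreover,

$$\iint(\rho_k+\rho)|u_k-u|^2\to0.\tag{6.4}$$

In particular, $\rho_ku_k\otimes u_k\rightharpoonup\rho u\otimes u$ in $L^1(Q)$.

(ii) $\theta_k\to\theta>0$ a.e. and in $L^q(Q)$ for $q<\alpha+8/d$.

(iii) If also $\rho_k\to\rho$ and $Du_k\to Du$ in measure, then the limit satisfies (W1), (W3) and (W4).

*Proof.* (i) Measures embed compactly in $X^*$. The convergence of $\rho_k$ and $m_k$ therefore follows from the Arzelà–Ascoli theorem and (6.1). Pairing with the weakly convergent $u_k$ gives $m=\rho u$. It also shows that $\iint m_k\cdot u_k$, $\iint m_k\cdot u$ and $\iint\rho_k|u|^2$ all tend to $\iint\rho|u|^2$. Thus $\iint\rho_k|u_k-u|^2\to0$. Since $|u_k-u|^2$ is bounded in $L^1(0,T;X)$, we may replace $\rho_k$ by $\rho$.

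(ii) We argue as in [17]. Consider the Young measure of $(\rho_k,\theta_k)$, with variables $(r,\vartheta)$. By (6.2) it is carried by $\{\vartheta>0\}$, and by (6.1) $\nabla\theta_k$ is bounded in $L^2$.

Apply Lemma 5.3 with $G_k=G(\theta_k)$, where $G$ is bounded and Lipschitz. The choice $f_k=b(\rho_k)$, with $b\in\mathcal B$ bounded, shows that $r$ and $\vartheta$ are independent.

The choice $f_k=\eta_k$ is also allowed. Indeed, for $\varphi\ge0$, (W3) says that the bounded function $\int\eta_k\varphi$ is nondecreasing up to a term bounded in $W^{1,1}(0,T)$. We obtain

$$c_v\rho\operatorname{Cov}(\log\vartheta,G(\vartheta))+\tfrac{4a}3\operatorname{Cov}(\vartheta^3,G(\vartheta))=0.$$

For strictly increasing $G$, this forces the law of $\vartheta$ to be a Dirac mass.

(iii) Korn's inequality and (6.4) give $u_k\to u$ in measure. Vitali's theorem handles (W1), (W4), $\eta_k$ and $\eta_ku_k$. The fields $\sqrt{\kappa(\theta_k)}\nabla\theta_k/\theta_k$ converge weakly in $L^2$ to $\sqrt{\kappa(\theta)}\nabla\theta/\theta$, while $\sqrt{\kappa(\theta_k)}$ converges strongly in $L^2$. This identifies the entropy flux. The entropy production is lower semicontinuous, by Fatou's lemma and weak lower semicontinuity of the $L^2$ norm. ∎

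### 6.3. Solutions with bounded divergence

The usefulness of a bound on $\operatorname{div}u$ is known from [16].

**Proposition 6.3.** Let $\delta>0$ and $0<\varepsilon<1$, and let the data be regular. There is a triple satisfying (W1), (W3), (W4), and (W2) with an error $R$, such that

$$\|\nabla u\|_{L^p(Q)}\le C,\qquad\|R\|_{L^2(0,T)}\le C\sqrt\varepsilon .$$

The constant $C$ may depend on $\delta$. It is independent of $\varepsilon$ and uniform along convergent sequences of data.

*Proof.* **Step 1: Galerkin solutions.** Let $X_n$ be the space of trigonometric vector polynomials of degree at most $n$, with $u_0\in X_n$. Choose $q=q_n\ge2$ so that $\|\operatorname{div}v\|_\infty\le(1+1/n)\|\operatorname{div}v\|_q$ on $X_n$. Put

$$
\begin{gathered}
y=\|\operatorname{div}u\|_q,\qquad\pi=\varepsilon y^{2-q}|\operatorname{div}u|^{q-2}\operatorname{div}u,\\
S^\varepsilon(\theta,Du)=S(\theta,Du)+\varepsilon\theta^2(\operatorname{div}u)I,
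\end{gathered}
$$

with $\pi=0$ if $y=0$. Then $\|\pi\|_1\le\varepsilon y$ and $\int\pi\operatorname{div}u=\varepsilon y^2$.

Let $K(\theta)=\int_0^\theta\kappa$. We seek $u(t)\in X_n$, solve the continuity equation by characteristics, and require

$$\frac d{dt}\int\rho u\cdot\varphi=\int\big(\rho u\otimes u-S^\varepsilon+(P-\pi)I\big):\nabla\varphi\qquad(\varphi\in X_n),\tag{6.5}$$

$$(c_v\rho+4a\theta^3)(\partial_t+u\cdot\nabla)\theta-\Delta K(\theta)=S^\varepsilon:Du+\big(\pi-\rho\theta-\tfrac{4a}3\theta^4\big)\operatorname{div}u.\tag{6.6}$$

Local existence follows from Schauder's theorem. Freeze a continuous pair $(u,\theta)$ with $\|u-u_0\|_{X_n}\le1$ and $\frac12\min\theta_0\le\theta\le2\max\theta_0$, and compute $\rho$. Integrating (6.5) and inverting the mass matrix gives a new velocity, Lipschitz in time. In the variable $w=K(\theta)$, equation (6.6) becomes the linear equation

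$$A(\partial_t+u\cdot\nabla)w-\Delta w=f,\qquad A=(c_v\rho+4a\theta^3)/\kappa(\theta),$$

with $A$ continuous and positive and $f$ bounded. Its unique strong solution has $\partial_tw$ and $\nabla^2w$ integrable to every finite power, and satisfies the Krylov–Safonov estimate [22, Chapter VII]. The resulting map is continuous and compact for the uniform norm. For short times it preserves the above set, by the maximum principle.

With $P_{\rm th}=\rho\theta+\frac a3\theta^4$, the solution satisfies

$$\frac d{dt}\int\Big(\tfrac12\rho|u|^2+\frac{\delta\rho^\gamma}{\gamma-1}\Big)+\int S^\varepsilon:Du+\varepsilon y^2=\int P_{\rm th}\operatorname{div}u.\tag{6.7}$$

Adding the integral of (6.6) gives (W4). Dividing (6.6) by $\theta$ gives (W3).

Lemma 6.1 bounds $P_{\rm th}$ in $L^{p'}(Q)$. Indeed, $4p'<\alpha+8/d$. For $d=3$ we have $\rho\in L^\infty L^{5/3}$ and $\theta\in L^5L^{15}$. For $d=2$ we have $\rho\in L^\infty L^2$ and $\theta\in L^5L^j$ for all $j<\infty$. Thus (6.7) and Korn's inequality give

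$$\iint|\nabla u|^p+\varepsilon\int_0^Ty^2\le C.\tag{6.8}$$

Consequently $\rho$ lies between positive constants independent of $n$, and $u$ is bounded in $X_n$. Since $\theta\kappa(\theta)$ is comparable to $K(\theta)$, equation (6.6) gives

$$-C_nw\le(\partial_t+u\cdot\nabla)w-A^{-1}\Delta w\le C_n(1+w).$$

So $\theta$ stays between positive constants, and the solution extends to $[0,T]$.

**Step 2: the limit $n\to\infty$.** Lemma 6.2 applies. We may assume $y_n\rightharpoonup y$ in $L^2(0,T)$, so that $\|\operatorname{div}u(t)\|_\infty\le y(t)$. By the renormalized equation we may also assume $\rho_n^\gamma(t)\overset*\rightharpoonup Y(t)$ for all $t$.

The functions $\theta_n^2\operatorname{div}u_n$ are bounded in $L^2(Q)$. Hence $S^\varepsilon(\theta_n,Du_n)-P_nI\rightharpoonup\bar\sigma$ in $L^{p'}(Q)$. The limit solves the momentum equation with total stress $\bar\sigma$ and error $\varepsilon y$.

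Apply Lemma A.1 with $\zeta=1$ and

$$\mathcal K=\{\varphi:\|\varphi\|_{W^{1,p}}\le\lambda,\ \|\operatorname{div}\varphi\|_\infty\le\lambda^{p/2}\}.$$

Let $h=\|u\|_{W^{1,p}}+y^{2/p}\in L^p(0,T)$. Where $h\le\lambda$, the velocity $u(t)$ is a maximizer, so $F'\ge-\int\bar\sigma:\nabla u-\varepsilon y^2$. Where $h>\lambda$,

$$|F'|\lesssim h\|\rho u\otimes u-\bar\sigma\|_{p'}+h^2+h^{p/2}y\in L^1(0,T).$$

Also $F(t)\le\frac12\int\rho|u|^2(t)$, with equality at $t=0$ for large $\lambda$. Letting $\lambda\to\infty$ gives, for a.e. $t$,

$$\tfrac12\int\rho|u|^2(t)\ge\tfrac12\int\rho_0|u_0|^2-\int_0^t\!\!\int\bar\sigma:\nabla u-\varepsilon\int_0^ty^2.\tag{6.9}$$

**Step 3: strong convergence.** Put $v_n=u_n-u$ and $N(t)=\int(Y-\rho^\gamma)(t)\ge0$. Lemma 5.1 gives $\frac d{dt}\int\rho^\gamma=-(\gamma-1)\int\rho^\gamma\operatorname{div}u$. Combine this with (6.9) and the time integral of (6.7). Both $S^\varepsilon(\theta_n,Du)$ and $\rho\theta_n+\frac a3\theta_n^4$ converge strongly in $L^{p'}(Q)$. By (2.1), for a.e. $t$,

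$$
\begin{aligned}
\frac{\delta N(t)}{\gamma-1}+\limsup_n\int_0^t\!\!\int\Big[\Lambda_0|Dv_n|^p&+\varepsilon\theta_n^2|\operatorname{div}v_n|^2\\
&-\theta_n(\rho_n-\rho)\operatorname{div}v_n\Big]\le\delta\int_0^tyN.
\end{aligned}
$$

The last two terms in the bracket add up to at least $-|\rho_n-\rho|^2/(4\varepsilon)$. Since the densities are bounded, uniform convexity gives $\limsup_n\int_0^t\int|\rho_n-\rho|^2\lesssim\int_0^tN$.

Gronwall's lemma yields $N=0$. Hence $\rho_n\to\rho$ and $Du_n\to Du$ in measure. This identifies $\bar\sigma$, and Lemma 6.2(iii) applies. Moving the term $\varepsilon\theta^2(\operatorname{div}u)I$ into the error gives $R\lesssim\varepsilon y$. Estimate (6.8) completes the proof. ∎

### 6.4. Fixing the approximating sequence

From now on, $(\rho_k,u_k,\theta_k)$ is one of the following sequences.

* **Case I** ($\delta>0$). These are the solutions of Proposition 6.3 with $\varepsilon=1/k$ and regular data converging to the given data.
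* **Case II** ($\delta=0$, $d=2$). These are solutions from Theorem 4.1 with $\delta_k=1/k$ and data $(\min\{\rho_0,k^{1/4}\},u_0,\theta_0)$. Here $R_k=0$.

The treatment of Case I never uses Case II, so there is no circularity. Set

$$g_k=g[u_k]=C_0(1+M_s\nabla u_k),$$

with $C_0$ as in Lemma A.2. Let $\Theta_k=1$ in Case I and $\Theta_k=M_\ell(1+\theta_k)$ in Case II.

**Lemma 6.4.** $\iint g_k^p/\Theta_k+\iint g_k^s\lesssim1$.

*Proof.* In Case I this is the maximal theorem.

In Case II we use a maximal function as a weight, as in [20]. By the Coifman–Rochberg theorem, $(Mf)^\tau\in A_1$ for $0<\tau<1$, with a constant independent of $f$. Since $p/s>1+1/\ell$, the weights $\Theta_k(t)^{-1}$ lie uniformly in $A_{p/s}\subset A_p$. The weighted bounds for $M$ and for singular integrals [13, Chapter 7] give

$$\int\frac{(M_s\nabla u_k)^p}{\Theta_k}\lesssim\int\frac{|\nabla u_k|^p}{\Theta_k}\lesssim\int\frac{|Du_k|^p}{\Theta_k}\le\int\frac{|Du_k|^p}{\theta_k}.$$

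Now use (6.1). By (6.2), $\Theta_k$ is bounded in $L^\ell(Q)$. Hölder's inequality and (2.4) then bound $g_k$ in $L^s(Q)$. ∎

Thus $u_k$ is bounded in $L^s(0,T;X)$, and $S_k=S(\theta_k,Du_k)$ is bounded in $L^{s/(p-1)}(Q)$, where $s/(p-1)>1$.

## 7. Estimates for the pressure

We use the test functions of Lions and Feireisl [15, 23]. Their divergence is bounded, their gradient lies in $L^\infty L^q$, and their time derivative lies in $L^sL^q$, for all $q<\infty$. Since each $\rho_k$ belongs to $L^\infty L^\gamma$, they are admissible by mollification.

### 7.1. Equi-integrability

**Lemma 7.1.** There is $\beta>0$ such that, for all $N\ge1$,

$$\iint_{\{\rho_k>2N\}}P_k\lesssim N^{-\beta}+\|R_k\|_{L^1}.\tag{7.1}$$

Moreover, a subsequence satisfies all the hypotheses of Lemma 6.2.

*Proof.* Let $b(r)=b_1(r/N)$, where $b_1$ increases smoothly from $0$ on $[0,1]$ to $1$ on $[2,\infty)$. Put $h=b(\rho_k)$ and test with $\chi(t)\mathcal Nh$, where $\chi\in C_c^\infty(0,T)$ and $0\le\chi\le1$. By (W1), up to $O(\|R_k\|_1)$,

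$$
\begin{aligned}
\iint\chi P_k\Big(h-\int h\Big)=\iint\Big[&\chi S_k:\nabla\mathcal Nh-\chi'm_k\cdot\mathcal Nh\\
&-\chi m_k\cdot\big(\mathcal C(u_k,h)-\mathcal N(\hat b(\rho_k)\operatorname{div}u_k)\big)\Big].
\end{aligned}
$$

The functions $h$ and $\hat b(\rho_k)$ are uniformly bounded. At each time they vanish outside a set of measure $\lesssim1/N$. Also, $P_k$ and $m_k$ are bounded in $L^\infty L^1$.

Use Lemma 5.2(a) and the bound $\mathcal N:L^{s_0}\to L^\infty$ for $d<s_0<s$. They show that every term other than $\iint\chi P_kh$ is $\lesssim(1+\|\chi'\|_1)N^{-\beta}$. Letting $\chi\uparrow1$ with $\|\chi'\|_1\le2$ proves (7.1). Together with (6.2), this makes $P_k$ equi-integrable.

The equicontinuity of $m_k$ follows from (W2). It remains to treat

$$f_k=(1+|u_k|)\rho_k(|\log\rho_k|+|\log\theta_k|).$$

In Case I, $f_k$ is bounded in some $L^q(Q)$, $q>1$, because $\rho_k$, $\log\theta_k$ and $u_k$ are bounded in $L^\infty L^{5/3}$, $L^2L^6$ and $L^sL^\infty$, respectively.

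In Case II, (7.1) gives $\iint\rho_k^{1+\beta/2}\theta_k\lesssim1$. Let $I_k$ be the set of times at which $\|\log\theta_k\|_{H^1}+\|u_k\|_\infty\le A$. By Trudinger's inequality, $\int(\theta_k^j+\theta_k^{-j})\le C(A,j)$ on $I_k$ for every $j$. Furthermore,

$$\rho^{1+\beta/4}\le\rho^{1+\beta/2}\theta+\theta^{-1-4/\beta}.$$

Hence $f_k\mathbf 1_{I_k}$ is bounded in some $L^q(Q)$, $q>1$. The complement of $I_k$ has measure $\lesssim A^{-2}$. By (6.1), it contributes $\lesssim\int_{I_k^c}(1+\|u_k\|_\infty)\,dt\lesssim A^{-1}$ to $\iint f_k$. ∎

### 7.2. The Young measure

Let $(\rho,u,\theta)$ be the limit given by Lemma 6.2. Then $\Theta_k\to\Theta$ in measure, where $\Theta=1$ in Case I and $\Theta=M_\ell(1+\theta)$ in Case II.

Let $\nu=(\nu_z)_{z\in Q}$ be the Young measure of $(\rho_k,\nabla u_k,g_k)$, with variables $(r,\xi,g)$. Note that $|\xi|\le g$ and $g\ge1$. We write $\langle f\rangle$ or $\bar f$ for $\int f\,d\nu_z$, and $[f]_q=\langle|f|^q\rangle^{1/q}$. Inside averages,

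$$D=\xi^{\rm sym},\qquad S=S(\theta(z),D),\qquad P=P(r,\theta(z)),\qquad\sigma=S-PI.$$

Lower semicontinuity gives

$$\iint\Big[\frac{\langle g^p\rangle}\Theta+\frac{\langle|D|^2+|D|^p\rangle}\theta\Big]<\infty.\tag{7.2}$$

The sequence $\sigma_k=S_k-P_kI$ is equi-integrable, so it converges weakly in $L^1$ to $\bar\sigma$. By (6.4), for $b\in\mathcal B$,

$$\partial_tm+\operatorname{div}(\rho u\otimes u)=\operatorname{div}\bar\sigma,\qquad m(0)=\rho_0u_0,\tag{7.3}$$

$$\partial_t\bar b+\operatorname{div}(\bar bu)=-\langle\hat b\operatorname{tr}\xi\rangle,\qquad\bar b(0)=b(\rho_0).\tag{7.4}$$

### 7.3. Oscillation of the pressure

The next estimate is a pointwise counterpart of Feireisl's bound on the oscillation defect measure [15]. Its pointwise form will allow us to divide by $\theta$.

**Lemma 7.2.** For a.e. $z$ and every $f\in L^p(\nu_z)$,

$$\langle|P-\bar P||f|\rangle\lesssim[D]_2[f]_2+[D]_p^{p-1}[f]_p.\tag{7.5}$$

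In particular, $[\sigma]_{p'}<\infty$ almost everywhere.

*Proof.* Take a bounded $b\in\mathcal B$ and $0\le\chi\in C_c^\infty(Q)$. Put $b_k=b(\rho_k)$, $h_k=\chi(b_k-\bar b)$ and $v_k=u_k-u$. We first prove

$$\iint\chi^2\langle(P-\bar P)b\rangle=\lim_k\iint\chi S_k:\nabla\mathcal Nh_k.\tag{7.6}$$

Both sides are unchanged when a constant is added to $b$, so assume $b(0)=0$. By (W1), $h_k(t)\overset*\rightharpoonup0$ for a.e. $t$. By (W1), (6.4) and (7.4),

$$\partial_th_k+\operatorname{div}(h_ku_k+\chi\bar bv_k)=B_k,\qquad B_k\rightharpoonup0\ \text{ in }L^s(Q).$$

Test the momentum equation with $\chi\mathcal Nh_k$. The error tends to zero. By Lemma 5.2(b), so do all terms containing $\int h_k$ or an undifferentiated $\mathcal Nh_k$. Apart from the terms in (7.6), there remains

$$\iint\chi m_k\cdot\big[\mathcal C(u_k,h_k)+\mathcal NB_k-\mathcal N\operatorname{div}(\chi\bar bv_k)\big].$$

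The first summand tends to zero by Lemma 5.2(b). The second does because $m_k$ converges in $C([0,T];X^*)$ and $\mathcal NB_k\rightharpoonup0$ in $L^s(0,T;X)$.

For the third, compactness of $X\subset C(\mathbb T^d)$ gives, for every $\tau>0$,

$$\max_{\operatorname{supp}\rho(t)}|v|\le\tau\|v\|_X+C(t,\tau)\Big(\int\rho(t)|v|^2\Big)^{1/2}.$$

By (6.4), we may assume $\int\rho(t)|v_k(t)|^2\to0$ for a.e. $t$. Since $\|v_k\|_X$ is bounded in $L^s(0,T)$ with $s>2$, it follows that $\max_{\operatorname{supp}\rho(t)}|v_k|\to0$ in $L^2(0,T)$. As $|\bar b|\lesssim\min\{1,\rho\}$, we get $\bar bv_k\to0$ in $L^2L^\infty$. Lemma 5.2(c) and (6.1) now dispose of the third summand. This proves (7.6).

For $N\ge1$, put $D_N=\min\{|D|,N\}$. By (2.1),

$$|S|\lesssim D_N+D_N^{p-1}+|D|^{p-1}\mathbf 1_{\{|D|\ge N\}}.$$

Fix $1<e<s/(p-1)$. In (7.6), estimate these three parts by Hölder's inequality with exponents $(2,2)$, $(p',p)$ and $(e,e')$. Use also

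$$\limsup_k\|\nabla\mathcal Nh_k\|_{L^q(Q)}^q\lesssim\iint\chi^q\langle|b|^q\rangle .$$

Shrinking $\chi$ to a Lebesgue point gives

$$|\langle(P-\bar P)b\rangle|\lesssim[D]_2[b]_2+[D]_p^{p-1}[b]_p+\big[|D|^{p-1}\mathbf 1_{\{|D|\ge N\}}\big]_e[b]_{e'}.$$

The last term vanishes as $N\to\infty$. Apply this to a countable family of functions $b$ that is uniformly dense in $C_0[0,\infty)$. By approximation, the resulting inequality holds for all bounded Borel $b$, outside one null set of $z$.

Finally, let $b$ be $\operatorname{sgn}(P-\bar P)$ times the conditional expectation of $\min\{|f|,j\}$ given $r$, and let $j\to\infty$. ∎

## 8. An estimate for the stress below the natural exponent

Call $\lambda>1$ *regular* if $\nu_z\{g=\lambda\}=0$ for a.e. $z$. All but countably many levels are regular. For smooth $\zeta(x)\ge0$, put

$$d_\zeta(t,x)=\min\{1,\operatorname{dist}(x,\operatorname{supp}(\zeta\rho(t)))\}.$$

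**Proposition 8.1.** There are constants $C=C(d)$ and $C_\lambda$ with the following property. For regular $\lambda$, define

$$
\begin{aligned}
A_\lambda={}&\langle(\sigma-\bar\sigma):\xi\,\mathbf 1_{\{g\le\lambda\}}\rangle-C\lambda\langle|\sigma-\bar\sigma|\mathbf 1_{\{g>\lambda\}}\rangle\\
&-C_\lambda(1+|u|^2)\langle|r-\rho|\rangle\mathbf 1_{\{g[u]>\lambda\}}.
\end{aligned}
$$

Then $A_\lambda\in L^1(Q)$, and for every smooth $\zeta\ge0$ and a.e. $t$,

$$\int\zeta A_\lambda\le C\lambda\int|\nabla\zeta|\,d_\zeta\,\langle|\sigma|\rangle.\tag{8.1}$$

*Proof.* **Step 1: convergence of the truncations.** Let $L^k_t,F_k$ and $L_t,F$ be the functionals of Appendix A for $(\rho_k,u_k)$ and $(\rho,u)$, with $\mathcal K=\mathcal K_\lambda$. Let $\varphi_k=u_k^\lambda$ and $u^\lambda$ be the truncations from Lemma A.2. We may assume that $\varphi_k$ and $\nabla\varphi_k$ converge weakly-$*$ in $L^\infty(Q)$ to $\varphi$ and $\nabla\varphi$, with $\varphi(t)\in\mathcal K_\lambda$.

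By Lemma 6.2(i), $L^k_t\to L_t$ uniformly on $[0,T]\times\mathcal K_\lambda$. Hence $F_k\to F$ uniformly. By (A.3),

$$\tfrac12\int\zeta\rho|\varphi_k-u^\lambda|^2\le F(t)-L_t(\varphi_k(t))\to0$$

uniformly in $t$. Thus $\varphi=u^\lambda$ a.e. on $\{\zeta\rho>0\}$, so $\varphi(t)$ also maximizes $L_t$. Using Lemma 6.2(i) again,

$$\operatorname*{ess\,sup}_t\int\zeta(\rho_k+\rho)\big(|\varphi_k-\varphi|^2+|\varphi_k-u^\lambda|^2\big)\to0.\tag{8.2}$$

The common Lipschitz bound turns (8.2) into pointwise convergence on $\operatorname{supp}(\zeta\rho(t))$. Consequently,

$$\limsup_k|\varphi_k-\varphi|\le C\lambda d_\zeta\qquad\text{a.e. in }Q.\tag{8.3}$$

**Step 2: the two chain rules.** Let $0\le\psi\in C_c^\infty(0,T)$. Uniform convergence gives $\int\psi F_k'\,dt\to\int\psi F'\,dt$. Apply Lemma A.1 to the $k$th equation with maximizer $\varphi_k$, and to (7.3) with maximizer $\varphi$.

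The last integral in (A.2) passes to the limit by (6.4), (8.2) and $|\nabla\zeta|^2\lesssim\zeta$. For the same reasons,

$$\zeta\rho_k\big[(u_k-\varphi_k)\otimes u_k-(u-u^\lambda)\otimes u\big]\to0\quad\text{in }L^1(Q).$$

Using also $\sigma_k\rightharpoonup\bar\sigma$ and $\nabla\varphi_k\overset*\rightharpoonup\nabla\varphi$, we obtain $J_1+J_2+J_3\to0$, where

$$
\begin{aligned}
J_1&=\iint\psi\zeta(\sigma_k-\bar\sigma):\nabla\varphi_k,\\
J_2&=-\iint\psi\zeta(\rho_k-\rho)\big((u-u^\lambda)\otimes u\big):\nabla\varphi_k,\\
J_3&=\iint\psi\,\sigma_k:\big((\varphi_k-\varphi)\otimes\nabla\zeta\big).
\end{aligned}
$$

**Estimate for $J_1$.** We have $\nabla\varphi_k=\nabla u_k$ on $\{g_k\le\lambda\}$, and $|\nabla\varphi_k|\le C\lambda$ almost everywhere. Since $\sigma_k$ is equi-integrable and $\lambda$ is regular, $\liminf J_1$ is at least the integral of $\psi\zeta$ times the first two terms of $A_\lambda$.

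**Estimate for $J_2$.** Since $u^\lambda=u$ on $\{g[u]\le\lambda\}$,

$$\limsup|J_2|\le C_\lambda\iint\psi\zeta(1+|u|^2)\langle|r-\rho|\rangle\mathbf 1_{\{g[u]>\lambda\}}.$$

**Estimate for $J_3$.** Equi-integrability and (8.3) give $\limsup|J_3|\le C\lambda\iint\psi|\nabla\zeta|d_\zeta\langle|\sigma|\rangle$.

Since $\psi$ is arbitrary, (8.1) follows. ∎

The term $J_3$ is the flux responsible for the gap in [29]. We have not shown that it vanishes. The factor $d_\zeta$ makes it negligible at almost every point occupied by fluid.

**Corollary 8.2.** Almost everywhere on $\{\rho>0\}$,

$$\Lambda_0\langle|D-Du|^2+|D-Du|^p\rangle\le\langle(P-\bar P)\operatorname{tr}\xi\rangle.\tag{8.4}$$

*Proof.* Fix a smooth $\zeta_0\ge0$ that is positive exactly on the unit ball. For a.e. $t$, (8.1) holds for all $\zeta=\zeta_0((\cdot-x_1)/\tau)$ with $x_1$ and small $\tau$ rational.

Let $x_0$ be a density point of $\{\rho(t)>0\}$ and a Lebesgue point of $A_\lambda(t)$ and $\langle|\sigma|\rangle(t)$. If $|x_1-x_0|<\tau/2$ and $\tau\to0$, then $d_\zeta=o(\tau)$ uniformly on $B_\tau(x_1)$. Dividing (8.1) by $\tau^d$ gives $A_\lambda(t,x_0)\le0$.

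Now let $\lambda\to\infty$ through a sequence of regular levels. At a.e. point, $g[u]$, $[g]_p$ and $[\sigma]_{p'}$ are finite. Dominated convergence for $\nu_z$ gives $\langle(\sigma-\bar\sigma):\xi\rangle\le0$. Finally,

$$\langle(S-\bar S):\xi\rangle=\langle(S(\theta,D)-S(\theta,Du)):(D-Du)\rangle,$$

and (2.1) applies. ∎

## 9. Compactness of the density

**Proposition 9.1.** In both cases, $\rho_k\to\rho$ in $L^1(Q)$.

We must show that $r=\rho(z)$ holds $\nu_z$-almost surely. This is automatic where $\rho=0$.

### 9.1. Proof in Case I

Put $w=\operatorname{tr}\xi-\operatorname{div}u$ and $Y=\langle r^\gamma\rangle\ge\rho^\gamma$. The right side of (8.4) equals $\theta\langle(r-\rho)w\rangle+\delta\langle r^\gamma w\rangle$. Young's inequality therefore gives

$$-\langle r^\gamma w\rangle\lesssim\big\langle\min\{(\theta|r-\rho|)^2,(\theta|r-\rho|)^{p'}\}\big\rangle.$$

The quantity $r^\gamma-\rho^\gamma-\gamma\rho^{\gamma-1}(r-\rho)$ is $\gtrsim\rho^{\gamma-2}|r-\rho|^2$ if $|r-\rho|\le\rho$, and $\gtrsim|r-\rho|^\gamma$ otherwise. Since $p'<\gamma\le2$, we obtain

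$$-\langle r^\gamma w\rangle\lesssim\omega(Y-\rho^\gamma),\qquad\omega=\theta^2\rho^{2-\gamma}+\theta^\gamma.\tag{9.1}$$

The bounds $\rho\in L^\infty L^\gamma$, $\theta\in L^5L^{15}$ and $\nabla u\in L^p$ imply

$$\rho(\omega+|\operatorname{div}u|)\in L^1(Q).\tag{9.2}$$

We use a logarithmic functional, in the spirit of [8, 10]. For $\tau>0$, choose $f\in C^1(\mathbb R)$ that is constant on $(-\infty,-1]$ and satisfies $f(V)=\log(1+V/\tau)$ for $V\ge0$. Define

$$\Phi(\rho,Z)=\rho f(V),\qquad V=\frac{Z-\rho^\gamma}{1+Z}.$$

Where $f'(V)\ne0$, we have $\rho^\gamma\le1+2Z$. Hence $\nabla\Phi$ is bounded and $|\partial_Z\Phi|\le C_\tau\rho/(1+Z)$.

Let $b_N(r)=T_N(r^\gamma)$. Then $|\hat b_N|\lesssim b_N$, $\hat b_N\to(\gamma-1)r^\gamma$, and $\hat b_N$ is a uniformly Lipschitz function of $r^\gamma$. Since $\langle w\rangle=0$ and $\delta|r^\gamma-\tilde r^\gamma|\le|P(r,\theta)-P(\tilde r,\theta)|$,

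$$|\langle\hat b_Nw\rangle|\lesssim[P-\bar P]_{p'}[w]_p\in L^1(Q),$$

by (7.2) and (7.5).

Apply Lemma 5.1 to $(\rho,\bar b_N)$, using (7.4) and $\rho\in L^{p'}(Q)$. Let $N\to\infty$ by dominated convergence. With $V$ now evaluated at $(\rho,Y)$, we get for a.e. $t$

$$
\int\rho f(V)(t)=-\int_0^t\!\!\int\rho f'(V)\Big[\frac{\gamma V}{1+Y}\operatorname{div}u+(\gamma-1)\frac{1+\rho^\gamma}{(1+Y)^2}\langle r^\gamma w\rangle\Big].
$$

Here $V\ge0$ and $0\le Vf'(V)\le1$. By (9.1),

$$\int\rho\log(1+V/\tau)(t)\lesssim\iint\rho(\omega+|\operatorname{div}u|),$$

uniformly in $\tau$. Letting $\tau\to0$ and using (9.2) gives $V=0$ on $\{\rho>0\}$. Thus $\langle r^\gamma\rangle=\langle r\rangle^\gamma$, and strict convexity finishes the proof. ∎

### 9.2. Proof in Case II

Now $P-\bar P=\theta(r-\rho)$. Apply (7.5) with $f=|D|+\langle|D|\rangle$ and divide by $\theta$. By (7.2),

$$\big\langle(|r-\rho|+\langle|r-\rho|\rangle)|D|\big\rangle\lesssim\frac{\langle|D|^2+|D|^p\rangle}\theta\in L^1(Q).\tag{9.3}$$

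Corollary 8.2 gives

$$\langle(r-\rho)\operatorname{tr}\xi\rangle\ge0\qquad\text{a.e. in }Q.\tag{9.4}$$

With these two facts we can follow the scheme of [15].

First, $\rho$ satisfies (W1). Let $b\in C^1[0,\infty)$ be constant on $[L,\infty)$. Lemma 5.1 and (7.4) give

$$\partial_tb(\bar T_N)+\operatorname{div}(b(\bar T_N)u)+\hat b(\bar T_N)\operatorname{div}u=-b'(\bar T_N)\langle\hat T_N\operatorname{tr}\xi\rangle.$$

On $\{\bar T_N\le L\}$,

$$|\hat T_N(r)|\le T_N(r)\mathbf 1_{\{r>N\}}\le\big(|r-\rho|+\langle|r-\rho|\rangle+L\big)\mathbf 1_{\{r>N\}}.$$

By (9.3), the right side of the equation tends to zero in $L^1(Q)$. Since $\bar T_N\to\rho$, (W1) follows for this $b$. Adding multiples of the continuity equation gives all $b\in\mathcal B$.

Next put $q_N=T_N-T_{1/N}$ and $H_N(r)=r\int_0^rq_N(y)y^{-2}\,dy$. Then $H_N\in\mathcal B$, the function $\hat H_N=q_N$ is $1$-Lipschitz, $q_N(r)\to r$, and $0\le H_N''(r)\uparrow1/r$. Subtracting (W1) from (7.4) gives

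$$\int\big(\langle H_N\rangle-H_N(\rho)\big)(t)=-\int_0^t\!\!\int\langle(q_N(r)-q_N(\rho))\operatorname{tr}\xi\rangle.$$

By (9.3) and (9.4), the right side has a nonpositive limit. The left side increases to $\int(\langle r\log r\rangle-\rho\log\rho)(t)$. Strict convexity finishes the proof. ∎

## 10. Proof of the main results

### 10.1. Integration over the truncation level

**Lemma 10.1.** Suppose that, for a.e. $t$,

$$\int\Big\langle\frac{g^p}{\log(e+g)}\Big\rangle(t,x)\,dx<\infty.\tag{10.1}$$

Then $(\rho,u,\theta)$ is a weak solution.

*Proof.* By Proposition 9.1, $\sigma-\bar\sigma=S-\bar S$ and the last term of $A_\lambda$ vanishes. Take $\zeta=1$ in (8.1), so that the right side is zero.

Let $\langle\!\langle\cdot\rangle\!\rangle$ denote integration against $\nu_z\otimes\nu_z$, with the second variable marked by a tilde. For $\Xi=\xi\mathbf 1_{\{g\le\lambda\}}$,

$$\langle(S-\bar S):\Xi\rangle=\tfrac12\langle\!\langle(S-\tilde S):(\Xi-\tilde\Xi)\rangle\!\rangle.$$

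Where $g,\tilde g\le\lambda$, use (2.1). Elsewhere, use $|\Xi-\tilde\Xi|\le2\lambda$ and $|S-\tilde S|\lesssim\max\{g,\tilde g\}^{p-1}$. The latter bound also controls the second term of $A_\lambda$. We obtain

$$I(\lambda):=\int\langle\!\langle|D-\tilde D|^p\mathbf 1_{\{g,\tilde g\le\lambda\}}\rangle\!\rangle\,dx\lesssim\lambda\int\langle g^{p-1}\mathbf 1_{\{g>\lambda\}}\rangle\,dx.\tag{10.2}$$

For a.e. $t$, this holds on a countable dense set of levels. By right continuity it then holds for all $\lambda>1$.

Multiply (10.2) by $(\lambda\log\lambda)^{-1}$ and integrate. Fubini's theorem gives

$$
\int_e^\infty\frac{I(\lambda)}{\lambda\log\lambda}\,d\lambda
\lesssim\int\Big\langle g^{p-1}\mathbf 1_{\{g>e\}}\int_e^g\frac{d\lambda}{\log\lambda}\Big\rangle dx
\lesssim\int\Big\langle\frac{g^p}{\log(e+g)}\Big\rangle dx<\infty.
$$

The function $I$ is nonnegative and nondecreasing, while $\int_e^\infty d\lambda/(\lambda\log\lambda)=\infty$. Hence $I\equiv0$. The law of $D$ is therefore a Dirac mass at a.e. point of $Q$, including the vacuum.

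Thus $Du_k\to Du$ in measure and $\bar\sigma=S(\theta,Du)-P(\rho,\theta)I$. Equation (7.3) becomes (W2), and Lemma 6.2(iii) gives (W1), (W3) and (W4). ∎

### 10.2. Proof of Theorem 4.1

In Case I we have $\Theta=1$, so (7.2) implies (10.1). Lemma 10.1 gives a weak solution. The bound in $L^p(0,T;W^{1,p})$ follows from Proposition 6.3 and (6.3). ∎

### 10.3. Proof of Theorem 4.2

Theorem 4.1 provides the sequence of Case II. For a.e. $t$ we have $\theta(t)\in H^1(\mathbb T^2)$. The maximal theorem and Trudinger's inequality give, uniformly for $q\ge2\ell$,

$$\|\Theta(t)\|_q\lesssim\|1+\theta(t)\|_q\lesssim\sqrt q\,\|1+\theta(t)\|_{H^1}.$$

Consequently $\int e^{p\Theta(t)}\,dx<\infty$. Distinguishing the cases $\Theta\le\log(e+g)$ and $\Theta>\log(e+g)$, we find

$$\frac{g^p}{\log(e+g)}\le\frac{g^p}\Theta+e^{p\Theta}.$$

Together with (7.2), this proves (10.1). Lemma 10.1 completes the proof. ∎

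## Appendix A. Lipschitz truncation with a density weight

### A.1. The chain rule in time

Let $\rho\ge0$ and $m$ be weakly-$*$ continuous curves of measures on $\mathbb T^d$ with $\partial_t\rho+\operatorname{div}m=0$. Suppose that $\rho(t)\in L^1$ and $m(t)=\rho(t)u(t)$, with $u(t)$ continuous, for a.e. $t$. Assume that for smooth $\varphi(x)$ and $t_1<t_2$,

$$\Big|\int(m(t_2)-m(t_1))\cdot\varphi-\int_{t_1}^{t_2}\!\!\int(\rho u\otimes u-\sigma):\nabla\varphi\Big|\le\|\operatorname{div}\varphi\|_\infty\int_{t_1}^{t_2}R.\tag{A.1}$$

Here $R\in L^1(0,T)$, and $m$, $\rho u\otimes u$, $\sigma$ belong to $L^1(0,T;L^{q'})$ for some $q\in(d,\infty]$.

Fix a smooth $\zeta(x)\ge0$. Let $\mathcal K$ be a nonempty convex set of vector fields that is bounded in $W^{1,q}$, is closed under uniform convergence, and satisfies $\sup_{\mathcal K}\|\operatorname{div}\varphi\|_\infty<\infty$. It is compact in $C(\mathbb T^d)$. Define

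$$L_t(\varphi)=\int\zeta\big(m(t)\cdot\varphi-\tfrac12\rho(t)|\varphi|^2\big),\qquad F(t)=\max_{\varphi\in\mathcal K}L_t(\varphi),$$

$$
\begin{aligned}
G(t,\varphi)={}&-\int\zeta\big[\sigma-\rho(u-\varphi)\otimes u\big]:\nabla\varphi-\int\sigma:(\varphi\otimes\nabla\zeta)\\
&+\int\rho(u\cdot\nabla\zeta)\big(u\cdot\varphi-\tfrac12|\varphi|^2\big).
\end{aligned}\tag{A.2}
$$

The maximizers of $L_t$ are exactly the minimizers of $\int\zeta\rho|u-\varphi|^2$ over $\mathcal K$. By convexity, any maximizer $\varphi^*$ satisfies

$$F(t)-L_t(\varphi)\ge\tfrac12\int\zeta\rho|\varphi-\varphi^*|^2\qquad(\varphi\in\mathcal K).\tag{A.3}$$

The following is an envelope theorem; compare [25]. Maximizers need not be unique in the presence of vacuum, and Section 8 uses the fact that the formula holds for all of them.

**Lemma A.1.** The function $F$ is absolutely continuous. For a.e. $t$ and every maximizer $\varphi$ of $L_t$,

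$$|F'(t)-G(t,\varphi)|\le R(t)\|\operatorname{div}(\zeta\varphi)\|_\infty.$$

*Proof.* For $\varphi\in\mathcal K$, mollification allows us to use $\zeta\varphi$ in (A.1) and $\zeta|\varphi|^2/2$ in the continuity equation. This gives

$$\Big|L_{t_2}(\varphi)-L_{t_1}(\varphi)-\int_{t_1}^{t_2}G(t,\varphi)\,dt\Big|\le\|\operatorname{div}(\zeta\varphi)\|_\infty\int_{t_1}^{t_2}R.$$

Since $\sup_{\mathcal K}|G(\cdot,\varphi)|$ has an integrable majorant, $F$ is absolutely continuous.

Let $t$ be a point of differentiability of $F$ that is also a Lebesgue point of $R$ and of the $L^{q'}$-valued functions $m$, $\rho u\otimes u$ and $\sigma$. If $\varphi$ maximizes $L_t$, then

$$F(t+h)-F(t)\ge L_{t+h}(\varphi)-L_t(\varphi).$$

Divide by $h$ and let $h\to0$ from each side. ∎

### A.2. Construction of the test function

Let $u\in L^s(0,T;X)$ satisfy (6.3). By Morrey's inequality, we can fix $C_0\ge1$, depending only on $d$, $s$ and the constant in (6.3), such that $g[u]=C_0(1+M_s\nabla u)$ satisfies

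$$|u(t,x)|\le g[u](t,x),\qquad|u(t,x)-u(t,y)|\le g[u](t,x)\,|x-y|\quad\text{for all }y.\tag{A.4}$$

Only the value of $g[u]$ at $x$ appears on the right; this relies on $s>d$. Let

$$\mathcal K_\lambda=\{\varphi:\ |\varphi_i|\le\lambda,\ \operatorname{Lip}\varphi_i\le\lambda,\ i=1,\dots,d\}.$$

**Lemma A.2.** There is a measurable family $u^\lambda(t)$ of maximizers of $L_t$ over $\mathcal K_\lambda$ such that

$$u^\lambda=u\quad\text{and}\quad\nabla u^\lambda=\nabla u\qquad\text{a.e. on }\{g[u]\le\lambda\}.$$

*Proof.* The measurable selection theorem provides a measurable family of maximizers $\varphi(t)$. At a fixed time, define

$$u_i^-(x)=\min_y\big(u_i(y)+\lambda|x-y|\big),\qquad u_i^+(x)=\max_y\big(u_i(y)-\lambda|x-y|\big).$$

These functions are $\lambda$-Lipschitz, and $u_i^-\le u_i\le u_i^+$. Set

$$u_i^\lambda=\operatorname{med}\big\{-\lambda,\ \operatorname{med}\{u_i^-,\varphi_i,u_i^+\},\ \lambda\big\},$$

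where $\operatorname{med}$ denotes the median of three numbers. Then $u^\lambda\in\mathcal K_\lambda$, and $u_i^\lambda$ lies pointwise between $\varphi_i$ and $u_i$. Hence $|u-u^\lambda|\le|u-\varphi|$, so $u^\lambda$ is again a maximizer.

If $g[u](t,x)\le\lambda$, then (A.4) gives $u_i^-(x)=u_i(x)=u_i^+(x)\in[-\lambda,\lambda]$. Therefore $u^\lambda(t,x)=u(t,x)$. The gradients of two Sobolev functions agree almost everywhere on their coincidence set. ∎
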